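\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dil}{\mathrm{dil}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\e}{\epsilon}

\title{Rigidity of invariant measures on geodesic planes}
\author{Claude}
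\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a hyperbolic 3-manifold of finite volume, Ratner's theorem says that an ergodic $\PSL(2,\RR)$-invariant probability measure on the frame bundle is either Haar measure or is carried by a closed geodesic plane. In infinite volume the invariant measures are usually infinite, and her theorem does not apply to them.

\medskip
We prove the same classification for locally finite measures in every hyperbolic 3-manifold which has finitely generated fundamental group, no cusps, and limit set the whole sphere. This includes the infinite cyclic cover of a closed fibered manifold. For an arbitrary Kleinian group, we show that an ergodic locally finite measure is carried by a closed plane or is a restriction of Haar measure, provided that a typical plane contains three bounded geodesic rays with distinct endpoints. The number three is sharp.

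\medskip
The proof samples the geodesics of each plane by a random walk which keeps returning to a fiber, or more generally to a compact set. This replaces the infinite measure by a probability measure, to which we apply a cross-ratio argument.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a discrete subgroup of $G=\PSL(2,\mathbb{C})$, with limit set $\Lambda\subset S^2$ and quotient $M=\Gamma\backslash\HH^3$. The frame bundle of $M$ is $X=\Gamma\backslash G$. The subgroup $H=\PSL(2,\RR)$ acts on $X$ on the right, and its orbits project to the geodesic planes of $M$. A plane in $\HH^3$ is determined by its circle at infinity, and the space of oriented circles is $\calC=G/H$. Locally finite $H$-invariant measures $m$ on $X$ correspond to locally finite $\Gamma$-invariant measures $\sigma$ on $\calC$. We call $\sigma$ the \emph{transverse measure} of $m$, and we keep this notation throughout.

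\medskip
The example to have in mind comes from a closed hyperbolic 3-manifold which fibers over the circle. If $\Gamma$ is the fundamental group of the fiber $S$, then $M$ is homeomorphic to $S\times\RR$ and has infinite volume. Its limit set is the whole sphere, parametrized by the Cannon--Thurston map \cite{CT}.

\medskip
Ratner \cite{Rat} classified the finite $H$-invariant measures on $X$. The measure classification problem in infinite volume asks for the locally finite ones. There are two evident collections of such measures.

\begin{definition}
An \emph{invariant measure} is a non-zero, locally finite, $H$-invariant Borel measure on $X$. We say that it is
\begin{itemize}
\item a \emph{closed orbit measure} if it is carried by a single closed $H$-orbit, and
\item of \emph{Haar type} if it is a constant multiple of the restriction of Haar measure to an $H$-invariant Borel set.
\end{itemize}
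\end{definition}

Our first result solves the problem for manifolds without cusps all of whose ends are degenerate.

\begin{theorem}\label{thm:degenerate}
Suppose that $\Gamma$ is finitely generated and torsion-free, has no parabolic elements, and has limit set $S^2$. Then every ergodic invariant measure is either a multiple of Haar measure or a closed orbit measure. In the second case, the stabilizer in $\Gamma$ of the corresponding circle is non-elementary.
\end{theorem}

We make no assumption of periodicity or of bounded geometry. Theorem \ref{thm:degenerate} comes from a result which holds for every discrete group. Call a point of $S^2$ \emph{bounded} if it is the endpoint of a geodesic ray whose image in $M$ is bounded.

\begin{theorem}\label{thm:general}
Suppose that $\Gamma$ is any discrete subgroup of $G$ and that $m$ is an ergodic invariant measure. If $\sigma$-almost every circle contains at least three bounded points, then $m$ is a closed orbit measure or is of Haar type.
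\end{theorem}

Two bounded points are not enough. If $\Gamma$ is a cocompact Fuchsian group, then the circles orthogonal to $\Lambda$ correspond to geodesics in $\HH^2$, and every geodesic current gives an invariant measure.

\begin{corollary}\label{cor:cc}
Suppose that $\Gamma$ is convex cocompact. Then every ergodic invariant measure is a closed orbit measure, is of Haar type, or is carried by circles $C$ with $|C\cap\Lambda|\le2$. If $M$ is acylindrical, then the last case does not occur for measures carried by planes which meet the interior of the convex core.
\end{corollary}

\begin{proof}
Every limit point of a convex cocompact group is bounded, so the first statement follows from Theorem \ref{thm:general} and ergodicity. A plane meets the interior of the convex core exactly when its circle separates $\Lambda$. In the acylindrical case such a circle meets $\Lambda$ in an infinite set \cite{MMO2}.
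\end{proof}

\begin{corollary}\label{cor:unique}
There are closed fibered hyperbolic 3-manifolds whose fiber group preserves, up to scale, exactly one non-zero locally finite measure on the space of circles.
\end{corollary}

\begin{proof}
The fundamental group of the Weeks manifold has no non-trivial element of real trace \cite[Section 5.3]{MR}, so it has no non-elementary Fuchsian subgroup. The manifold has a fibered finite cover \cite{Agol2}. Apply Theorem \ref{thm:degenerate} to the fiber group, and use the ergodic decomposition.
\end{proof}

McMullen, Mohammadi and Oh \cite{MMO2} ask whether a plane in a quasifuchsian manifold with $|C\cap\Lambda|>2$ must be closed or dense in the interior of the convex core. Corollary \ref{cor:cc} proves an analogue for measures, with the same threshold, for all convex cocompact groups. It does not answer their topological question. We also do not decide whether, in Corollary \ref{cor:cc}, Haar measure is ergodic on the set of circles with $|C\cap\Lambda|>2$. In the setting of Theorem \ref{thm:degenerate} it is ergodic, and so the classification there is complete.

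\subsection{Typical geodesics in a plane}

We follow the work of Gadre, Maher, Pfaff and Uyanik \cite{GMPU} on fibered manifolds in asking how geodesics return to a fiber. They tell measures on $S^2$ apart by the time that typical geodesics spend near a fiber, and they find two kinds of behavior.
\begin{itemize}
\item For Lebesgue measure, this time is a vanishing proportion of the total.
\item For the hitting measure of a suitable random walk which stays in the fiber, it is a definite proportion of the total.
\end{itemize}
The first behavior is the obstacle to measure classification. An invariant measure samples the geodesics of each plane by Lebesgue measure on its circle, and these geodesics need not return to a compact set with positive frequency. The second behavior resembles our remedy. We keep the transverse measure $\sigma$, but inside each plane we sample geodesics by a random walk which is tied to the fiber. This gives a probability space, on which the ergodic theorem and Lusin's theorem are available.

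\medskip
The method needs the walk to escape to infinity in its plane at linear speed. The obstruction is the following case of Zimmer's notion of amenability \cite{Zim}.

\begin{definition}
An invariant measure $m$ is \emph{amenable} if there is a measurable map $\tau\colon X\to\Prob(\partial\HH^2)$ such that, for each $h\in H$, we have $\tau(xh)=h^{-1}\tau(x)$ almost everywhere. Equivalently, one can choose a probability measure $\tau_C$ on $\sigma$-almost every circle $C$, measurably and $\Gamma$-equivariantly.
\end{definition}

We prove three statements.

\begin{theorem}\label{thm:trichotomy}
Suppose that $\Gamma$ is a discrete subgroup of $G$ and that $m$ is an ergodic invariant measure which is not amenable. Then $m$ is a closed orbit measure or is of Haar type.
\end{theorem}

\begin{theorem}\label{thm:nonamenable}
Suppose that $m$ is an ergodic invariant measure, and that $\sigma$-almost every circle contains at least three bounded points. Then $m$ is not amenable.
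\end{theorem}

\begin{theorem}\label{thm:bounded}
Suppose that $\Gamma$ is as in Theorem \ref{thm:degenerate}. Then every circle contains at least three bounded points.
\end{theorem}

Theorem \ref{thm:general} follows at once from the first two. Section \ref{sec:background} fixes notation and states the results that we quote. Section \ref{sec:rigidity} proves Theorem \ref{thm:trichotomy}. Section \ref{sec:bounded} proves Theorems \ref{thm:nonamenable} and \ref{thm:bounded}, and then Theorem \ref{thm:degenerate}.

\subsection{Remarks on related work}

Locally finite measures invariant under a horospherical subgroup have been classified in many cases. See Burger \cite{Bur1}, Roblin \cite{Rob} and Winter \cite{Win} for geometrically finite manifolds, Sarig \cite{Sar} and Oh and Pan \cite{OP} for abelian covers, and Landesberg and Lindenstrauss \cite{LL} for other geometrically infinite manifolds. For a one-parameter unipotent subgroup of $G$, Mohammadi and Oh \cite{MO} study the ergodicity of one particular measure.

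\medskip
For the group $H$, the closest earlier results concern orbit closures. These are due to McMullen, Mohammadi and Oh \cite{MMO1,MMO2} and Benoist and Oh \cite{BO} for acylindrical manifolds, and to Mj \cite{MjP} for degenerate manifolds. See \cite{Oh} for a survey, and Miller \cite{Mil} for recent work on arithmeticity and totally geodesic submanifolds in infinite volume. A description of the closed invariant sets does not classify measures, as it leaves open the possibility of singular measures of full support. We know of no earlier classification of locally finite $H$-invariant measures for a doubly degenerate group, or for an acylindrical group of infinite covolume.

\medskip
Several of our steps adapt known arguments. Conditional measures along the lines contracted by a random walk are the central tool of Benoist and Quint \cite{BQ}; see also \cite{BRH,EskL}. Our walk is not independent of its position, so we have to correct these measures by an infinite product. On the other hand it is reversible, which lets us obtain their invariance from a cross-ratio argument of the kind used by Babillot \cite{Bab}. Proposition \ref{prop:speed} is a form of the Furstenberg--Ledrappier criterion \cite{Led}, and Proposition \ref{prop:atom} follows Burger's proof of relative property (T) \cite{Bur2}. Theorem \ref{thm:nonamenable} is modelled on results about the ends of invariant random graphs \cite{Ada,BLPS}. Proposition \ref{prop:halfplane} refines the fact, from \cite{MMO2}, that a fixed compact set meets every plane, and Lemma \ref{lem:round} is suggested by Guirardel's indecomposability for $\RR$-trees \cite{Gui}.

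\section{Background}\label{sec:background}

\subsection{The normal direction to a plane}

Write $\mathfrak{sl}(2,\mathbb{C})=\mathfrak{h}\oplus W$, where $\mathfrak h=\mathfrak{sl}(2,\RR)$ and $W=i\mathfrak h$. We write $hw$ for the adjoint action of $h\in H$ on $w\in W$, so that $e^wh=he^{h^{-1}w}$. This action preserves the form $\ip{v}{w}=-\mathrm{tr}(vw)$, of signature $(2,1)$.

Let $|\cdot|$ be the Frobenius norm, and let $B_r\subset W$ be the open ball of radius $r$. The norm defines a left-invariant metric on $G$, and so a metric on $X$. For this metric $d(x,xe^w)\le|w|$, and each right translation is Lipschitz. Let $o\in\HH^2\subset\HH^3$ be the point fixed by $\mathrm{PSO}(2)$. The operator norm of $h$ on $W$ is $\|h\|=e^{d(o,ho)}$.

Put $w_\infty=\left(\begin{smallmatrix}0&i\\0&0\end{smallmatrix}\right)$, and $w_{k\infty}=kw_\infty$ for $k\in\mathrm{PSO}(2)$. This assigns a unit null vector $w_\xi$ to each $\xi\in\partial\HH^2$, and $hw_\xi$ is a positive multiple of $w_{h\xi}$. The circles $e^{tw_\xi}H$ are tangent to $\partial\HH^2$ at $\xi$.

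\begin{lemma}\label{lem:linear}
The following statements hold.
\begin{enumerate}
\item We have $\ip{w_\xi}{w_\zeta}=0$ only if $\xi=\zeta$. For $w\ne0$, the function $\zeta\mapsto\ip{w}{w_\zeta}$ has at most two zeros.
\item If $h_no\to\xi$, then $|h_n^{-1}w|/\|h_n\|\to|\ip{w}{w_\xi}|$, uniformly for $|w|\le1$. If also $h_n^{-1}w\to0$, then $w\in\RR w_\xi$.
\item If the elements $h_n^{-1}h_{n+1}$ are bounded and $\frac1n\log\|h_n\|\to\chi>0$, then $h_no$ converges to a point $\xi\in\partial\HH^2$, and $|h_n^{-1}w_\xi|\le e^{-\chi n+o(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement says that a line meets a conic in at most two points, and that a tangent line meets it once. The limit in the second follows from the Cartan decomposition. If $h_n^{-1}w\to0$, then $w$ is null and orthogonal to $w_\xi$, so is a multiple of it. In the third, the angle at $o$ between $h_no$ and $h_{n+1}o$ is at most $e^{-\chi n+o(n)}$. So $h_no$ converges, and its angle $\theta_n$ with the limit satisfies the same bound. The Cartan decomposition gives $|h_n^{-1}w_\xi|=O(\|h_n\|^{-1}+\theta_n+\theta_n^2\|h_n\|)$.
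\end{proof}

\subsection{Transverse measures}

The map $w\mapsto e^wH$ is a chart for $\calC$ on a small ball in $W$. For $x=\Gamma g$, let $\sigma_x$ be the pullback of $\sigma$ to this ball by $w\mapsto ge^wH$. It does not depend on the choice of $g$, and for each $h\in H$,
\begin{equation}\label{eq:sigma}
\sigma_{xh}=h^{-1}\sigma_x\quad\text{near }0.
\end{equation}
In the local coordinates $(y,h)\mapsto xe^yh$ about $x$, the measure $m$ is $\sigma_x(dy)\,dh$, where $dh$ is Haar measure on $H$. If $m$ is ergodic and $\sigma$ has an atom, then $\sigma$ is carried by one $\Gamma$-orbit. This orbit is closed because $\sigma$ is locally finite, so $m$ is a closed orbit measure.

\medskip
For $x=\Gamma g$, put $C_x=gH$ and $p_x=go$. Let $F(C,p,q)\ge0$ be a measurable $\Gamma$-invariant function of a circle $C$ and two points $p,q$ in its plane. Since $H$ is unimodular and preserves $m$, we have the \emph{mass transport principle}
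\begin{equation}\label{eq:mtp}
\int_X\int F(C_x,p_x,q)\,dq\,dm(x)=\int_X\int F(C_x,q,p_x)\,dq\,dm(x),
\end{equation}
where $dq$ is area on the plane of $C_x$.

\medskip
Fix a finite symmetric set $S\subset H$ which contains the identity and generates a dense subgroup. Translation by $H$ is continuous for local convergence in measure. So a measurable set or map which is almost everywhere invariant, or equivariant, under $S$ has the same property under $H$.

\begin{lemma}\label{lem:almost}
Suppose that $\tau_k\colon X\to\Prob(\partial\HH^2)$ are measurable maps such that, for each $s\in S$, the total variation norm of $s\tau_k(xs)-\tau_k(x)$ tends to zero locally in measure. Then $m$ is amenable.
\end{lemma}

\begin{proof}
Take a weak-$*$ limit point $\tau$ in the dual of $L^1(X,m;C(\partial\HH^2))$. It takes values in probability measures, and $s\tau(xs)=\tau(x)$ almost everywhere for each $s\in S$.
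\end{proof}

\subsection{Leafwise measures}

Let $\mathcal M$ be the space of locally finite measures on $\RR$ with $0$ in their support, taken up to a positive scalar. We normalize by $\int(1-|t|)_+\,d\eta=1$ and use the vague topology. This makes $\mathcal M$ a separable metrizable space, on which the dilations $\dil(c)\colon t\mapsto ct$, for $c>0$, act continuously.

\begin{proposition}[{\cite[Section 4]{BQ}, \cite[Section 6]{EinL}}]\label{prop:leafwise}
Suppose that $\Phi$ is a Borel flow with discrete stabilizers on a standard probability space $(\Omega,\PP)$. The conditional measures of $\PP$ on orbit segments define an essentially unique measurable map $\omega\mapsto\eta^0_\omega\in\mathcal M$, with the following properties.
\begin{enumerate}
\item There is a conull set such that, whenever $\omega$ and $\Phi_t\omega$ both belong to it, $\eta^0_{\Phi_t\omega}$ is the translate of $\eta^0_\omega$ by $-t$.
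\item A Borel set $B$ is null if and only if $\eta^0_\omega\{t:\Phi_t\omega\in B\}=0$ for almost every $\omega$.
\item Multiplying $\PP$ by a positive density $f$ multiplies $\eta^0_\omega(dt)$ by $f(\Phi_t\omega)$. An isomorphism which takes orbits to orbits, and is linear in time on each orbit, takes leafwise measures to leafwise measures.
\end{enumerate}
\end{proposition}

We will also use the following criterion of De Philippis and Rindler. It is local, so it applies on manifolds.

\begin{theorem}[{\cite[Corollary 1.12]{DPR}}]\label{thm:dpr}
Suppose that $V_1,\dots,V_d$ are $\RR^d$-valued Radon measures on $\RR^d$ whose divergences are Radon measures. Suppose that $\mu$ is a positive Radon measure with $\mu\ll|V_i|$ for each $i$, and that the vectors $dV_i/d|V_i|$ span $\RR^d$ at $\mu$-almost every point. Then $\mu$ is absolutely continuous with respect to Lebesgue measure.
\end{theorem}

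\subsection{Ending laminations and Cannon--Thurston maps}\label{sec:ct}

Suppose that $\Gamma$ is as in Theorem \ref{thm:degenerate}. By tameness \cite{Agol1,CG}, the manifold $M$ has a compact core $N$ whose complement is a product. By Thurston's hyperbolization theorem, $N$ is uniformized by a convex cocompact group $\Gamma'\cong\Gamma$. So $\Gamma$ is word hyperbolic, and we identify $\partial\Gamma$ with the limit set of $\Gamma'$.

Each component $\Sigma$ of $\partial N$ faces a degenerate end. That is, there are simple closed curves on $\Sigma$ whose geodesic representatives leave every compact subset of $M$. They determine the ending lamination $\lambda$ of $\Sigma$, which is minimal and filling, and lies in the Masur domain if $\Sigma$ is compressible \cite{Can}. Let $\widetilde\lambda$ be its preimage in the universal cover of $\Sigma$.

A filling lamination in the Masur domain, or on an incompressible boundary component, is realized by a pleated surface in the convex cocompact manifold $\Gamma'\backslash\HH^3$; see \cite{Ota,NS}. Hence each leaf of $\widetilde\lambda$ has two endpoints in $\partial\Gamma$. They vary continuously with the leaf, and equivariantly under $\pi_1(\Sigma)\to\Gamma$. A \emph{leaf pair} is a $\Gamma$-translate of such a pair of endpoints, for some component $\Sigma$.

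\begin{theorem}[\cite{MjK}]\label{thm:mj}
The orbit map $\gamma\mapsto\gamma o$ extends to a continuous equivariant map $\iota\colon\Gamma\cup\partial\Gamma\to\HH^3\cup S^2$. Two distinct points of $\partial\Gamma$ have the same image if and only if they are joined by a finite chain of leaf pairs.
\end{theorem}

\section{Rigidity of measures}\label{sec:rigidity}

In this section we prove Theorem \ref{thm:trichotomy}. Throughout, $m$ is an ergodic invariant measure which is not amenable. The steps are as follows.

\begin{enumerate}
\item We define a reversible random walk along the $H$-orbits, with a stationary probability measure equivalent to $m$. It has positive speed in each plane.
\item A sample path converges to a point of its circle. We construct an equivariant conditional measure $\eta$ on the family of circles tangent to the given circle at that point.
\item By comparing four paths, we show that $\eta$ is invariant under dilations. So it is Lebesgue measure or a Dirac mass.
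\item In the first case $m$ is of Haar type, and in the second $\sigma$ has an atom.
\end{enumerate}

\subsection{A random walk in the planes}

Choose a $1$-Lipschitz function $\phi\colon X\to(0,1]$ with $\int\sqrt\phi\,dm<\infty$. Such a function exists because $m$ is locally finite: take a sum of compactly supported Lipschitz functions with rapidly decreasing coefficients. Put
\[
Z(x)=\sum_{s\in S}\phi(xs),\qquad p(x,s)=\frac{\phi(xs)}{Z(x)},\qquad \mu=\phi Z\,m .
\]
We scale $m$ so that $\mu$ is a probability measure. The walk steps from $x$ to $xs$ with probability $p(x,s)$. Since $p(x,s)\mu(dx)=\phi(x)\phi(xs)m(dx)$, it is reversible, with stationary measure $\mu$. It is ergodic, since each $p(x,s)$ is positive and $m$ is ergodic. We have $\log\phi\in L^1(\mu)$. As $Z\ge\phi$, there is a constant $C_1$ such that
\begin{equation}\label{eq:tv}
\sum_{s\in S}|p(x,s)-p(x',s)|\le C_1\frac{d(x,x')}{\phi(x)}\qquad\text{for all }x,x'\in X.
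\end{equation}

Let $P_x$ be the law on $S^\NN$ of the steps of the walk started at $x$. For $b=(b_1,b_2,\dots)$, write $b[n]=b_1\cdots b_n$. Give $\Omega=X\times S^\NN$ the product topology and the measure $\PP=\mu(dx)P_x(db)$. The shift $T(x,b)=(xb_1,(b_2,b_3,\dots))$ preserves $\PP$ and is ergodic. By the subadditive ergodic theorem, $\frac1n\log\|b[n]\|$ converges almost surely and in mean to a constant $\chi\ge0$.

\begin{proposition}\label{prop:speed}
We have $\chi>0$, so $b[n]o$ almost surely converges to a point $\xi(b)\in\partial\HH^2$. For almost every $x$, the law $\nu_x$ of $\xi(b)$ under $P_x$ has no atoms.
\end{proposition}

\begin{proof}
Let $U$ be an independent point of $\partial\HH^2$, distributed by the visual measure $\Leb$ at $o$. Put $Y_n=b[n]U$, and let $\tau_n(x)$ be the law of $Y_n$ given $x$. The density of $h\,\Leb$ is at most $\|h\|$. So the conditional mutual information satisfies
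\[
I(Y_n;b_1,\dots,b_n\mid x)\le\EE\,\KL(b[n]\Leb\,\|\,\Leb)\le\EE\log\|b[n]\|,
\]
where $\KL$ is relative entropy. By the chain rule, the Markov property and stationarity, the left side is $I_1+\dots+I_n$, where
\[
I_k=I(Y_k;b_1\mid x)=\int\sum_{s\in S}p(x,s)\,\KL\big(s\tau_{k-1}(xs)\,\|\,\tau_k(x)\big)\,d\mu(x).
\]
If $\chi=0$, then $I_k\to0$ along a subsequence. By Pinsker's inequality, $s\tau_{k-1}(xs)-\tau_k(x)$ then tends to zero in total variation, in measure, for each $s\in S$. Comparing with the case where $s$ is the identity, we see that Lemma \ref{lem:almost} applies, a contradiction. So $\chi>0$, and convergence follows from Lemma \ref{lem:linear}.

We have $\nu_x=\sum_sp(x,s)\,s\nu_{xs}$. The largest mass $u(x)$ of an atom of $\nu_x$ therefore satisfies $u(x)\le\sum_sp(x,s)u(xs)$, and so is almost everywhere constant. Suppose that it is positive, and let $D(x)$ be the finite set of atoms of this mass. Then $D(x)\subset sD(xs)$ for every $s\in S$, and equality holds because $S$ is symmetric. The uniform measure on $D(x)$ is equivariant, which is again a contradiction.
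\end{proof}

We write $w_b$ for $w_{\xi(b)}$. We will often use two paths $a$ and $b$ from the same point $x\sim\mu$, independent given $x$. By reversibility they form a two-sided stationary ergodic walk. Moving $n$ steps along $a$ and looking back gives
\[
\omega_n(a,b)=\big(xa[n],\,(a_n^{-1},\dots,a_1^{-1},b_1,b_2,\dots)\big)\in\Omega .
\]
The sequence $\omega_n(a,b)$ is stationary and ergodic, each term has law $\PP$, and $T^n\omega_n(a,b)=(x,b)$. Put $\rho_n(a,b)=|a[n]^{-1}w_b|$. By Lemma \ref{lem:linear} and Proposition \ref{prop:speed}, almost surely
\begin{equation}\label{eq:rho}
\rho_n(a,b)/\|a[n]\|\to|\ip{w_a}{w_b}|>0 .
\end{equation}

Let $C_0=\max_{s\in S}\log\|s\|$. Both $\log\|a[n]\|$ and $\log\rho_n(a,b)$ almost surely satisfy the hypothesis of the next lemma.

\begin{lemma}\label{lem:count}
Suppose that $t_0=0$, $|t_{n+1}-t_n|\le C_0$ and $t_n/n\to\chi$. For $t>0$, let $n(t)$ be the first $n$ with $t_n\ge t$. If $B\subset\NN$ has upper density at most $\e$, then $\{t:n(t)\in B\}$ has upper density at most $C_0\e/\chi$.
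\end{lemma}

\begin{proof}
The set where $n(t)=n$ lies in $(t_{n-1},t_n]$, and $n(t)/t\to1/\chi$.
\end{proof}

\subsection{Conditional measures along tangent circles}

Let $\Omega_0$ be the set of $(x,b)$ for which $\frac1n\log\|b[n]\|\to\chi$ and
\[
R(x,b)=\sum_{n\ge0}\frac{|b[n]^{-1}w_b|}{\phi(xb[n])}<\infty .
\]
The numerators decay exponentially, and $\log\phi(xb[n])=o(n)$ almost surely. So $\Omega_0$ is conull, and it is invariant under $T$. Define
\[
\Phi_t(x,b)=(xe^{tw_b},b).
\]
The points $xe^{tw_b}b[n]$ and $xb[n]$ are at distance at most $|t|\,|b[n]^{-1}w_b|$, which is eventually less than $\frac12\phi(xb[n])$. So $\Phi$ is a flow on $\Omega_0$. Its stabilizers are discrete, because $\Gamma$ is. For $\omega=(x,b)$ we have
\[
T\Phi_t\omega=\Phi_{c(\omega)t}T\omega,\qquad\text{where }c(\omega)=|b_1^{-1}w_b| .
\]

\begin{proposition}\label{prop:eta}
There are a conull set $\calE\subset\Omega_0$ and a measurable map $\omega\mapsto\eta_\omega\in\mathcal M$ with the following properties.
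\begin{enumerate}
\item The measure $\eta_\omega$ is equivalent to the leafwise measure $\eta^0_\omega$ of $\PP$ along $\Phi$.
\item If $\omega$ and $\Phi_t\omega$ lie in $\calE$, then $\eta_{\Phi_t\omega}$ is the translate of $\eta_\omega$ by $-t$.
\item Almost surely $\eta_{T\omega}=\dil(c(\omega))\,\eta_\omega$. Hence $\eta_{\omega_n(a,b)}=\dil(\rho_n(a,b))\,\eta_{(x,b)}$ almost surely.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $q(x,b)=p(xb_1,b_1^{-1})=\phi(x)/Z(xb_1)$, and
\[
D_\omega(t)=\prod_{n\ge0}\frac{q(T^n\Phi_t\omega)}{q(T^n\omega)} .
\]
The functions $\phi$ and $Z$ are Lipschitz, and $Z(xb[n+1])\ge\phi(xb[n])$. So for $t$ in a bounded set and $n$ large, the logarithm of the $n$th factor is at most a constant times the $n$th term of $R(\omega)$ in absolute value. Thus $D_\omega$ is positive and continuous. From the definition,
\[
D_\omega(t+t')=D_\omega(t)D_{\Phi_t\omega}(t')\qquad\text{and}\qquad D_\omega(t)=\frac{q(\Phi_t\omega)}{q(\omega)}D_{T\omega}(c(\omega)t).
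\]
Set $\eta_\omega=\eta^0_\omega/D_\omega$. The first identity and Proposition \ref{prop:leafwise}(1) give (2).

On the $\Phi$-invariant set $\{b_1=s\}$ the map $T$ is injective. By reversibility, it carries the restriction of $\PP$ to the measure $p(y,s^{-1})\,\PP(dy,db)$. By Proposition \ref{prop:leafwise}(3), almost surely
\[
\eta^0_\omega(dt)=q(\Phi_t\omega)\cdot\big(\dil(c(\omega)^{-1})\,\eta^0_{T\omega}\big)(dt)
\]
up to a scalar. Dividing by the second identity gives (3).
\end{proof}

\subsection{Cross-ratios}

\begin{proposition}\label{prop:dichotomy}
Either $\eta_\omega$ is almost surely Lebesgue measure, or it is almost surely the Dirac mass at $0$.
\end{proposition}

\begin{proof}
The stabilizer of $\eta_\omega\in\mathcal M$ in the group of dilations is a closed subgroup. It is $T$-invariant, so it is almost surely equal to a fixed subgroup $\Delta\subset\RR_{>0}$. We first show that $\Delta=\RR_{>0}$.

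Choose $\e<\chi/(4C_0)$. By Lusin's theorem there is a compact set $L\subset\calE$ with $\PP(L)>1-\e$, on which $\eta$ is continuous and has stabilizer $\Delta$. Let $a,a',b,b'$ be four paths from $x\sim\mu$, independent given $x$. Say that $n$ is \emph{good for $a$} if $\omega_n(a,b)$ and $\omega_n(a,b')$ both lie in $L$, and similarly for $a'$. By the ergodic theorem, almost surely the times which are not good for $a$ have density at most $2\e$, and the same holds for $a'$.

Apply Lemma \ref{lem:count} to $\log\rho_n(a,b)$ and to $\log\rho_n(a',b)$. As $4C_0\e/\chi<1$, there are times $n_k\to\infty$ good for $a$, and $n_k'\to\infty$ good for $a'$, such that
\[
\big|\log\rho_{n_k}(a,b)-\log\rho_{n_k'}(a',b)\big|\le C_0 .
\]
After passing to a subsequence, $\rho_{n_k}(a,b)/\rho_{n'_k}(a',b)$ converges to some $c>0$. We may also assume that $\omega_{n_k}(a,b)\to\omega\in L$ and $\omega_{n'_k}(a',b)\to\omega'\in L$. Proposition \ref{prop:eta}(3) and continuity give
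\[
\eta_\omega=\dil(c)\,\eta_{\omega'} .
\]

Now replace $b$ by $b'$. The points $\omega_n(a,b)$ and $\omega_n(a,b')$ have the same position in $X$ and the same first $n$ steps, so the limits $\omega$ and $\omega'$ do not change. By \eqref{eq:rho}, the ratio $\rho_{n_k}(a,b')/\rho_{n'_k}(a',b')$ converges to $c\kappa$, where $\kappa$ is the cross-ratio
\[
\kappa=\left|\frac{\ip{w_a}{w_{b'}}\,\ip{w_{a'}}{w_b}}{\ip{w_a}{w_b}\,\ip{w_{a'}}{w_{b'}}}\right| .
\]
So $\eta_\omega=\dil(c\kappa)\,\eta_{\omega'}$ as well, and $\kappa\in\Delta$ almost surely. Once the other three endpoints are fixed and distinct, Lemma \ref{lem:linear}(1) shows that $\kappa$ is a finite-to-one function of $\xi(b')$. As $\nu_x$ has no atoms, the law of $\kappa$ has none. Hence $\Delta$ is uncountable, and so is all of $\RR_{>0}$.

By Propositions \ref{prop:leafwise}(2) and \ref{prop:eta}(2), almost every $\eta_\omega$ is therefore preserved up to scalars by the dilations centered at $0$, and by those centered at $t$ for $\eta_\omega$-almost every $t$. If $\eta_\omega$ is not the Dirac mass, then we may take $t\ne0$. These two groups of dilations generate the orientation preserving affine group. Translations are commutators in this group, so they preserve $\eta_\omega$ exactly, and $\eta_\omega$ is Lebesgue measure. Finally, the set where $\eta_\omega$ is the Dirac mass is $T$-invariant, so is null or conull.
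\end{proof}

\subsection{The Lebesgue case}

\begin{proposition}\label{prop:haar}
Suppose that $\eta_\omega$ is almost surely Lebesgue measure. Then $m$ is of Haar type.
\end{proposition}

\begin{proof}
Let $\psi$ be the Gaussian density on $\RR$, and put $\PP'=\int\psi(t)\,(\Phi_t)_*\PP\,dt$. If $\PP'(B)=0$, then for almost every $\omega$ the set $\{t:\Phi_t\omega\in B\}$ is Lebesgue null. So $\PP\ll\PP'$, by Proposition \ref{prop:leafwise}(2).

Any three distinct vectors $w_\xi$ are linearly independent, and the support of almost every $\nu_x$ is infinite. By countability, we may choose closed arcs $J_1,J_2,J_3\subset\partial\HH^2$ such that
\begin{itemize}
\item the set $X'=\{x:\nu_x(J_i)>0\text{ for }i=1,2,3\}$ has positive measure, and
\item any three non-zero vectors, one from each of the convex cones spanned by $\{w_\xi:\xi\in J_i\}$, are linearly independent.
\end{itemize}
Identify the tangent spaces of $X$ with $\mathfrak h\oplus W$ using left-invariant vector fields. For $i\le3$, let $V_i$ be the projection to $X$ of the vector-valued measure $1_{\{\xi(b)\in J_i\}}\,w_b\,\PP'$. For a smooth compactly supported function $f$ on $X$,
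\[
\left|\int df(V_i)\right|=\left|\int_{\{\xi(b)\in J_i\}}\int\psi(t)\frac{d}{dt}f(xe^{tw_b})\,dt\,d\PP\right|\le\|\psi'\|_1\|f\|_\infty .
\]
So the divergence of $V_i$ is a finite measure. A linear functional on $W$ is equal to one on all the vectors $w_\xi$. Hence $|V_i|$ is equivalent to the projection of $1_{\{\xi(b)\in J_i\}}\PP'$, and $\mu|_{X'}\ll|V_i|$. The direction of $V_i$ lies in the $i$th cone.

Let $V_4,V_5,V_6$ be the products of $m$ with the vectors of a basis of $\mathfrak h$. They have zero divergence, since $m$ is $H$-invariant. By Theorem \ref{thm:dpr}, $\mu|_{X'}$ is absolutely continuous with respect to Haar measure. The absolutely continuous and singular parts of $m$ are both $H$-invariant, so by ergodicity $m$ is absolutely continuous. Its density is $H$-invariant, and hence is constant $m$-almost everywhere.
\end{proof}

\subsection{The Dirac case}

We will choose a second plane very near a typical one, and let both follow the same path until they separate. The first lemma says that the second plane is also typical. For a compact set $K\subset X$ and small $r>0$, consider the measure
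\[
Q_r(dx,dw)=1_K(x)\,\mu(dx)\,\frac{1_{B_r}(w)\,\sigma_x(dw)}{\sigma_x(B_r)} .
\]
Its total mass is at most one.

\begin{lemma}\label{lem:dominate}
There is a constant $C_K$ such that, for all small $r$, the image of $Q_r$ under $(x,w)\mapsto xe^w$ is at most $C_K\mu$.
\end{lemma}

\begin{proof}
The measures $\mu$ and $m$ are comparable on compact sets, so it suffices to work in one coordinate box $x=x_0e^yh$, with $m=\sigma_{x_0}(dy)\,dh$. For $y'$ near $y$, write $e^{-y}e^{y'}=e^{w_0}h_0$ with $w_0\in W$ and $h_0\in H$ small, and put $w=h^{-1}w_0$. Then
\[
xe^w=x_0e^{y'}h_0^{-1}h .
\]
The map $y'\mapsto w$ is uniformly bi-Lipschitz, and it takes $y$ to $0$ and $\sigma_{x_0}$ to $\sigma_x$. For fixed $y$ and $y'$, the map $h\mapsto h_0^{-1}h$ preserves Haar measure. So, for some constant $C$, the density of the image with respect to $m$ at transverse coordinate $y'$ is at most
\[
C\int_{|y-y'|\le Cr}\frac{\sigma_{x_0}(dy)}{\sigma_{x_0}(y+B_{r/C})} .
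\]
The domain of integration is covered by a bounded number of sets of diameter less than $r/C$, and each of them contributes at most one to the integral.
\end{proof}

\begin{lemma}\label{lem:concentrate}
Suppose that $\eta_\omega$ is almost surely the Dirac mass. Then there is a sequence $r_k\to0$ such that, for almost every $x$ and every $\Theta>1$,
\[
\sigma_x(B_{r_k/\Theta})/\sigma_x(B_{r_k})\to1 .
\]
\end{lemma}

\begin{proof}
Fix $K$ and $\Theta$, and put $f(r)=Q_r\{|w|\ge r/\Theta\}$. We show that the averages of $f(e^{-t})$ over $t\in[t_0,t_1]$ tend to zero as $t_1\to\infty$. The lemma then follows by a diagonal argument over $K$ and $\Theta$, and passage to a subsequence.

\medskip
\emph{Choice of constants.} Given $\e>0$, make the following choices in order.
\begin{itemize}
\item Choose a compact set $L\subset\calE$ with $\PP(L)>1-\e/(1+C_K)$, on which $\eta_\omega$ is the Dirac mass, $w_b$ is continuous, and $R$ is bounded by some $R_0$.
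\item By \eqref{eq:rho}, choose $A$ such that, with probability greater than $1-\e$,
\begin{equation}\label{eq:A}
\|a[j]\|\le A\rho_j(a,b)\quad\text{for all }j\ge0 .
\end{equation}
\item Choose $\alpha>0$ and $n_0$ such that, for $x$ outside a set of $\mu$-measure $\e$ and for each $w\in W$, the event
\begin{equation}\label{eq:alpha}
|a[n]^{-1}w|\ge\alpha\|a[n]\|\,|w|\quad\text{for all }n\ge n_0
\end{equation}
has $P_x$-probability greater than $1-\e$. This is possible by Lemma \ref{lem:linear}: since $\nu_x$ has no atoms and the unit sphere of $W$ is compact, $\sup_{|w|=1}\nu_x\{\xi:|\ip{w}{w_\xi}|\le2\alpha\}$ tends to zero with $\alpha$.
\item Choose $\delta>0$ with $C_1e^{C_0}AR_0\delta\le\e$.
\end{itemize}
For $r<\delta$, let $N=N(a)$ be the first $n$ with $r\|a[n]\|\ge\delta$. Then $r\|a[N]\|\le e^{C_0}\delta$, and $N\to\infty$ uniformly as $r\to0$. Let $\beta(r)$ be the probability, for the stationary walk, that $\omega_N(a,b)\notin L$. By the ergodic theorem, Lemma \ref{lem:count} and Fatou's lemma, the upper limit of the averages of $(1+C_K)\beta(e^{-t})$ is at most $C_0\e/\chi$.

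\medskip
\emph{Coupling.} Sample $(x,w)$ from $Q_r$, and put $x'=xe^w$. Sample paths $a\sim P_x$ and $a'\sim P_{x'}$, using a maximal coupling at each step for as long as they agree. If the first $j$ steps agree, then the two positions are within $r\|a[j]\|$ of each other. So by \eqref{eq:tv}, the next steps differ with conditional probability at most
\[
u_j=C_1r\|a[j]\|/\phi(xa[j]).
\]
It follows that the probability that the first disagreement occurs at a step $j+1$ with $u_0+\dots+u_j\le\e$ is at most $\e$. Sample also $b\sim P_x$ and $b'\sim P_{x'}$ independently. Let $\omega=\omega_{N(a)}(a,b)$, based at $x$, and let $\omega'=\omega_{N(a')}(a',b')$, based at $x'$.

Write $\omega=(y,\bar b)$. For $0\le i\le N$ we have $y\bar b[i]=xa[N-i]$ and $|\bar b[i]^{-1}w_{\bar b}|=\rho_{N-i}(a,b)/\rho_N(a,b)$. If \eqref{eq:A} holds, this gives
\begin{equation}\label{eq:back}
r\|a[N-i]\|\le e^{C_0}A\delta\,|\bar b[i]^{-1}w_{\bar b}| .
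\end{equation}
If also $\omega\in L$, then summing gives $u_0+\dots+u_{N-1}\le C_1e^{C_0}A\delta R(\omega)\le\e$. By Lemma \ref{lem:dominate}, the event $\omega'\notin L$ has measure at most $C_K\beta(r)$. We conclude that, outside an event of measure at most $4\e+(1+C_K)\beta(r)$, all of the following hold:
\begin{equation}\label{eq:good}
\text{\eqref{eq:A} and \eqref{eq:alpha} are true,}\qquad\omega,\omega'\in L,\qquad a_j=a_j'\text{ for }j\le N .
\end{equation}

\emph{Passage to the limit.} We claim that for small $r$, the conditions \eqref{eq:good} force $|w|<r/\Theta$. Suppose that this fails along a sequence $r\to0$. The paths of $\omega$ and $\omega'$ share their first $N$ steps, and their positions are $y$ and $ye^v$, where $v=a[N]^{-1}w$. By \eqref{eq:alpha},
\[
\alpha\delta/\Theta\le|v|\le e^{C_0}\delta .
\]
By \eqref{eq:back}, for $i\le N$,
\[
|\bar b[i]^{-1}v|=|a[N-i]^{-1}w|\le e^{C_0}A\delta\,|\bar b[i]^{-1}w_{\bar b}| .
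\]
Pass to a convergent subsequence. We obtain points $(y,\bar b)$ and $(ye^v,\bar b)$ of $L$, with $v\ne0$, for which the last bound on $|\bar b[i]^{-1}v|$ holds for every $i$. The bound tends to zero as $i\to\infty$, so $v=tw_{\bar b}$ with $t\ne0$, by Lemma \ref{lem:linear}(2). Thus two points of $L$ differ by $\Phi_t$. This contradicts Proposition \ref{prop:eta}(2), since $\eta$ is the Dirac mass at $0$ at both points.

So $f(r)\le4\e+(1+C_K)\beta(r)$ for all small $r$. The upper limit of the averages of $f(e^{-t})$ is therefore at most $(4+C_0/\chi)\e$, and $\e$ was arbitrary.
\end{proof}

\begin{proposition}\label{prop:atom}
Suppose that $\eta_\omega$ is almost surely the Dirac mass. Then $\sigma$ has an atom.
\end{proposition}

\begin{proof}
Suppose not. Let $\theta_k(x)$ be the normalized restriction of $\sigma_x$ to $B_{r_k}$, with $r_k$ as in Lemma \ref{lem:concentrate}. It is a probability measure on $W\setminus\{0\}$. For $s\in S$, equation \eqref{eq:sigma} shows that $s\theta_k(xs)$ is the normalized restriction of $\sigma_x$ to $sB_{r_k}$. Apply Lemma \ref{lem:concentrate} at $x$ and at $xs$, with $\Theta=e^{C_0}$. It shows that both $\theta_k(x)$ and $s\theta_k(xs)$ give mass tending to one to $B_{r_k}\cap sB_{r_k}$. Hence $s\theta_k(xs)-\theta_k(x)\to0$ in total variation, for almost every $x$.

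Each non-zero $w\in W$ determines a probability measure on $\partial\HH^2$, equivariantly. A null vector gives a Dirac mass. A spacelike vector gives the uniform measure on the two null lines orthogonal to it. A timelike vector gives the visual measure from the corresponding point of $\HH^2$. Averaging these measures over $\theta_k(x)$ gives maps $\tau_k$ as in Lemma \ref{lem:almost}. So $m$ is amenable, a contradiction.
\end{proof}

Propositions \ref{prop:dichotomy}, \ref{prop:haar} and \ref{prop:atom} together prove Theorem \ref{thm:trichotomy}.

\section{Bounded geodesics}\label{sec:bounded}

For a set $K\subset M$, we write $\widetilde K$ for its preimage in $\HH^3$.

\subsection{Three bounded points}

\begin{proof}[Proof of Theorem \ref{thm:nonamenable}]
For a compact set $K\subset M$ and a circle $C$ with plane $P$, let $F(C)$ be the set of endpoints of geodesic rays contained in $P\cap\widetilde K$. By ergodicity, we may choose $K$ so that $|F(C)|\ge3$ for almost every $C$. Let $K'$ be the closed $1$-neighborhood of $K$. The frames over $K'$ form a compact subset of $X$, of finite measure $m_0$. Consider any measurable equivariant rule in which only the points of $P\cap\widetilde K'$ send mass, and each sends at most $2$. By \eqref{eq:mtp}, the mass received has integral at most $2m_0$. We will contradict this. Below, sending mass to a point means spreading it uniformly over the unit disc in $P$ about that point.

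Suppose that $m$ is amenable, with equivariant measures $\tau_C$. By ergodicity, one of the following two cases holds for almost every $C$.

\medskip
\emph{Case 1: every atom of $\tau_C$ has mass less than $1/2$.} Then $\tau_C$ has a conformal barycenter in $P$ \cite{DE}. Let each point of $P\cap\widetilde K'$ send unit mass to the barycenter. This set has infinite area, so the points near the barycenter receive infinite mass, a contradiction.

\medskip
\emph{Case 2: $\tau_C$ has one or two atoms of mass at least $1/2$.} We apply the following rules for each such atom $\xi$. Take upper half-plane coordinates $(s,y)$ on $P$ with $\xi=\infty$. They are unique up to affine maps, and the rules will not depend on the choice. The set $F=F(C)\setminus\{\xi\}\subset\RR$ has at least two points. The vertical ray down to any point of $F$ eventually lies within $1/2$ of $\widetilde K$.

For $n\in\NN$, let each point $(s,y)\in\widetilde K'$ send unit mass to $(s,e^ny)$. Suppose that $F$ accumulates at $s_0\in\RR$. Given $k$, choose distinct points $s_1,\dots,s_k\in F$ within $1/10$ of $s_0$. For large $n$, the discs of radius $1/10$ about the points $(s_i,e^{-n})$ are disjoint and lie in $\widetilde K'$. Each of their points sends its mass to a point within $1/2$ of $(s_0,1)$. So every point within $1/2$ of $(s_0,1)$ receives mass at least a fixed multiple of $k$. Thus the mass received tends to infinity with $n$ on a set of positive area in $P$. By Fatou's lemma, this happens only for a null set of circles.

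So for almost every $C$, the set $F$ has no accumulation point in $\RR$. For $s_0\in F$, let $d(s_0)$ be the distance to the nearest other point of $F$, which is positive and finite. The regions
\[
\{(s,y):|s-s_0|<y<d(s_0)/2\},\qquad s_0\in F,
\]
are disjoint, and each meets $\widetilde K'$ in a set of infinite area. Let each point of this set send unit mass to $(s_0,d(s_0))$. The points near $(s_0,d(s_0))$ receive infinite mass, which is the required contradiction.
\end{proof}

\subsection{Degenerate manifolds}

From now on $\Gamma$ is as in Theorem \ref{thm:degenerate}, and we use the notation of Section \ref{sec:ct}. We show that a half-plane can avoid the core of $M$ only if its boundary circle contains the images of an open set of leaves of an ending lamination, and that this never happens.

Fix a component $\Sigma$ of $\partial N$. By Theorem \ref{thm:mj}, the two endpoints of a leaf of $\widetilde\lambda$ have the same image in $S^2$. This defines a continuous equivariant map $j\colon\widetilde\lambda\to S^2$, which is constant on leaves.

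\begin{lemma}\label{lem:round}
No non-empty open subset of $\widetilde\lambda$ is mapped by $j$ into a circle.
\end{lemma}

\begin{proof}
We first observe that a locally constant equivariant map $c$, from $\widetilde\lambda$ to any $\pi_1(\Sigma)$-set, is constant. Since $\lambda$ is compact, there is $\delta>0$ such that $c$ takes the same value at any two points within $\delta$ of each other. It is constant on leaves, and so takes the same value on asymptotic leaves. The complementary regions are finite-sided ideal polygons, so $c$ takes one value on the whole boundary of each. Extending by this value gives a locally constant map on the universal cover of $\Sigma$, which is connected.

Next, the image of $\pi_1(\Sigma)$ in $\Gamma$ preserves neither a point nor a circle in $S^2$. Otherwise it would be a finitely generated elementary or Fuchsian group without parabolics. It would then be convex cocompact, and its closed geodesics would stay in a compact subset of $M$, although the end is degenerate.

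Suppose that $j$ is constant on a non-empty open set $O\subset\widetilde\lambda$. By minimality every leaf meets a translate of $O$, and then so do all nearby leaves. So $j$ is locally constant, hence constant, and $\pi_1(\Sigma)$ fixes a point. This is impossible. By continuity, it follows that $j$ takes infinitely many values on every non-empty open set.

Now suppose that $j(O)$ lies in a circle. By minimality again, each point of $\widetilde\lambda$ has a neighborhood whose image lies in a circle. This circle is unique, since the image of any smaller neighborhood is infinite. So it is a locally constant equivariant function of the point. It is therefore constant, and $\pi_1(\Sigma)$ preserves a circle, which is also impossible.
\end{proof}

\begin{proposition}\label{prop:halfplane}
There is a compact set $K\subset M$ such that $\widetilde K$ meets every geodesic half-plane in $\HH^3$.
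\end{proposition}

\begin{proof}
Map a Cayley graph of $\Gamma$ to $\HH^3$ by the orbit map, sending edges to geodesic segments. Let $\widetilde K$ be its image. Suppose that a half-plane $P^+$, in a plane $P$ with circle $C$, misses $\widetilde K$. The circle bounds two closed discs $D_1$ and $D_2$, one on each side of $P$. Let $\xi$ be an interior point of the ideal boundary arc of $P^+$. Choose a convex neighborhood $\mathcal U$ of $\xi$ in $\HH^3\cup S^2$ with $\mathcal U\cap P\subset P^+$.

Let $z\in\iota^{-1}(\xi)$. As $\Gamma$ is hyperbolic and $\iota$ is continuous, $z$ has an open neighborhood $O$ in $\Gamma\cup\partial\Gamma$ such that word geodesics between points of $O\cap\Gamma$ have all their vertices in $\iota^{-1}(\mathcal U)$. The images of these geodesics lie in $\mathcal U\cap\widetilde K$, so they miss $P$. Thus $\iota(O\cap\Gamma)$ lies on one side of $P$, and $\iota(O\cap\partial\Gamma)$ lies in the corresponding disc $D_i$. We call $i$ the \emph{side} of $z$.

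Both sides occur. Indeed, $\iota(\partial\Gamma)=S^2$, so we may choose points $z_n\in\partial\Gamma$ whose images converge to $\xi$ from the interior of $D_i$. Any limit point of the $z_n$ lies in $\iota^{-1}(\xi)$ and has side $i$.

By Theorem \ref{thm:mj}, a finite chain of leaf pairs in $\iota^{-1}(\xi)$ joins a point of side $1$ to a point of side $2$. So some leaf pair has one point of each side. After translating by $\Gamma$, it is the pair of endpoints of a leaf of some $\widetilde\lambda$. The endpoints vary continuously, so each nearby leaf has one endpoint with image in $D_1$ and one with image in $D_2$. These two images are equal. Hence $j$ maps an open subset of $\widetilde\lambda$ into $D_1\cap D_2=C$, contradicting Lemma \ref{lem:round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $K$ be as in Proposition \ref{prop:halfplane}, and let $K'$ be its open $1$-neighborhood. Fix a large number $\ell$. For a unit vector $v$ tangent to a plane $P$ at $p$, let $P^+(v)\subset P$ be the half-plane beyond the perpendicular at distance $\ell$ along $v$. Its visual angle from $p$ tends to zero as $\ell\to\infty$.

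Each $P^+(v)$ meets $\widetilde K$. For each $\ell'$, the condition that the interior of $P^+(v)$ contains a point of $\widetilde K'$ at distance less than $\ell'$ from $p$ is open in the frame $(p,v,P)$. The frames over the closure of $K'$ form a compact set, so one value of $\ell'$ works for all of them.

Given a plane $P$, choose $p_0\in P\cap\widetilde K$ and a unit vector $v_0$ at $p_0$ tangent to $P$. Inductively, choose $p_{n+1}\in P^+(v_n)\cap\widetilde K'$ within $\ell'$ of $p_n$. Let $v_{n+1}$ be the direction at $p_{n+1}$ which continues the segment $[p_n,p_{n+1}]$. This gives a broken geodesic in $P$, with segments of length between $\ell$ and $\ell'$ and with small turning angles. If $\ell$ is large, it lies at Hausdorff distance at most $1$ from a geodesic ray, which leaves $p_0$ at an angle less than $\pi/3$ from $v_0$. The endpoint of this ray is bounded. Three choices of $v_0$ at mutual angles $2\pi/3$ give three distinct bounded points.
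\end{proof}

It remains to see that a measure of Haar type is a multiple of Haar measure. This is Hopf's classical argument, which we include for completeness.

\begin{lemma}\label{lem:hopf}
Haar measure on $X$ is ergodic for $H$.
\end{lemma}

\begin{proof}
The geodesic flow of a tame hyperbolic 3-manifold with limit set $S^2$ is ergodic \cite{Can}, and so conservative. The frame flow $x\mapsto xa_t$, where $a_t$ is the diagonal subgroup of $H$, is a compact extension of it and is also conservative. Fix $x_0\in X$, and put $u(x)=e^{-3d(x,x_0)}$, which is Lipschitz and integrable. Let $f$ be Lipschitz with compact support. By the ratio ergodic theorem,
\[
\int_0^{t}f(xa_s)\,ds\Big/\int_0^{t}u(xa_s)\,ds
\]
converges almost everywhere, as $t\to+\infty$ and as $t\to-\infty$, to the same function $\bar f$. These limits are dense among the flow-invariant functions in $L^1(u\,dx)$.

Moving $x$ by an element of the stable horospherical subgroup changes each of the two forward integrals by a bounded amount, while the denominator tends to infinity. So $\bar f$ is invariant under this subgroup, and similarly under the unstable one. These subgroups generate $G$, so $\bar f$ is constant. Hence the frame flow is ergodic, and therefore so is $H$.
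\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degenerate}]
Let $m$ be an ergodic invariant measure. By Theorems \ref{thm:bounded} and \ref{thm:nonamenable}, it is not amenable. By Theorem \ref{thm:trichotomy} and Lemma \ref{lem:hopf}, it is a multiple of Haar measure or a closed orbit measure. In the second case, let $C$ be a circle in the corresponding $\Gamma$-orbit. If the stabilizer of $C$ were elementary, it would preserve a probability measure on $C$. Translating this measure by $\Gamma$ would show that $m$ is amenable. So the stabilizer is non-elementary.
\end{proof}

\end{document}
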